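\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\numberwithin{prop}{section}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lmm}[prop]{Lemma}
\newtheorem{innermthm}{Theorem}
\newenvironment{mthm}[1]{\renewcommand\theinnermthm{#1}\innermthm}{\endinnermthm}
\newtheorem{innermcor}{Corollary}
\newenvironment{mcor}[1]{\renewcommand\theinnermcor{#1}\innermcor}{\endinnermcor}
\theoremstyle{definition}
\newtheorem{ex}[prop]{Example}
\newtheorem{defi}[prop]{Definition}
\newtheorem{claim}{Claim}
\numberwithin{equation}{section}

\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\scl}{scl}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\exc}{ex}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\tr}{tr}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ftwo}{\mathbb{F}_2}

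\title{Stable commutator length and primitivity rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Heuer's conjecture that every nontrivial element $w$ of the commutator subgroup of a free group satisfies $\scl(w)\geq(\pi(w)-1)/2$, where $\pi(w)$ is the primitivity rank.
More precisely, $w$ lies in the commutator subgroup of a subgroup of rank at most $2\scl(w)+1$, and has the same stable commutator length there.
The proof puts admissible surfaces in a standard form and uses homological conditions to move them, at a controlled cost, into finer graphs.
As an application, we confirm a conjecture of Hanany and Puder on word measures for the polynomial characters of unitary groups.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a free group and let $w\in[F,F]$ be nontrivial.
One can measure the complexity of $w$ by the surfaces that it bounds or by the subgroups that contain it.
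The first approach gives the \emph{stable commutator length}
\[
    \scl_F(w)=\lim_{n\to\infty}\frac{\cl_F(w^n)}{n}=\inf_\Sigma\frac{-\chi(\Sigma)}{2n(\Sigma)}.
\]
Here $\cl_F$ is commutator length, and $\Sigma$ ranges over the oriented surfaces in a $K(F,1)$, without closed components, whose boundary covers $w$ with degree $n(\Sigma)\geq1$.
Calegari \cite{cal-rat} showed that this number is rational and computable.
The second approach gives Puder's \emph{primitivity rank} \cite{puder}:
\[
    \pi(w)=\min\left\{\rk H\mid w\in H\leq F,\ w\textnormal{ belongs to no free basis of }H\right\}.
\]
This integer controls the fixed points of $w$-random permutations \cite{pp} and the subgroups of the one-relator group $F/\langle\!\langle w\rangle\!\rangle$ \cite{lw}.

\subsection*{Heuer's conjecture}

If $w$ is a product of $g$ commutators, then their $2g$ entries generate a subgroup in which $w$ is not primitive, so $\pi(w)\leq2\cl_F(w)$.
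Heuer \cite[Conjecture 6.3.2]{heuer} conjectured the stable form of this inequality, namely $\pi(w)\leq2\scl_F(w)+1$.
The difficulty is that a surface of degree $n$ only provides a subgroup of rank about $2n\scl_F(w)$, and $n$ may have to be large.

For $\pi(w)\leq2$, the conjecture follows from the bound $\scl_F(w)\geq1/2$ of Duncan and Howie \cite{dh}.
The work of Louder and Wilton \cite{lw,lw-unif} shows that this bound is strict when $\pi(w)\geq3$, by an amount that depends on $w$.
Cashen and Hoffmann \cite{ch} checked the conjecture by computer for short words.
It has also been approached through Wilton's stable primitivity rank \cite{wilton}, which is a lower bound for $2\scl_F(w)$; see \cite{sts} for a recent account of that invariant.
We know of no earlier lower bound for $\scl_F(w)$ that grows with $\pi(w)$.

We prove the conjecture in full.

\begin{mthm}{A}[Heuer's conjecture]
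Let $F$ be a free group and let $w\in[F,F]$ be nontrivial. Then
\[
    \scl_F(w)\geq\frac{\pi(w)-1}{2}.
\]
\end{mthm}

\subsection*{Subgroups of small rank}

The subgroup that we find has more structure than the conjecture requires.

\begin{mthm}{B}[Subgroups of small rank]
Let $F$ be a free group and let $w\in[F,F]$ be nontrivial.
Then there is a subgroup $H\leq F$ such that
\[
    w\in[H,H],\qquad\rk H\leq2\scl_F(w)+1,\qquad\scl_H(w)=\scl_F(w).
\]
\end{mthm}

For instance, every element of stable commutator length less than $1$ lies in the commutator subgroup of a subgroup of rank $2$.

\begin{ex}
The word $w=[a_1,b_1]\cdots[a_g,b_g]$ has $\scl(w)=g-\frac12$ \cite{cal-scl} and $\pi(w)=2g$ \cite{puder}, so both theorems are sharp.
There is no bound in the other direction, since $\scl$ is unbounded on the commutator subgroup of the free group of rank $2$, where $\pi\leq2$.
\end{ex}

\subsection*{Applications}

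Theorem A has a consequence for one-relator groups.

\begin{mcor}{C}
If $w\in[F,F]$ is nontrivial, then $F/\langle\!\langle w\rangle\!\rangle$ has a non-free subgroup generated by at most $2\scl_F(w)+1$ elements.
In particular, if all its two-generator subgroups are free, then $\scl_F(w)\geq1$.
\end{mcor}

It also has a consequence for random matrices.
Hanany and Puder \cite[Conjecture 1.13]{hp} predicted that the average of a stable irreducible character $\xi$ on a $w$-random element is $O\left((\dim\xi)^{1-\pi(w)}\right)$.
For unitary groups, Brodsky \cite{brodsky} proved this for certain small representations.
We obtain it for all polynomial representations.

\begin{mcor}{D}
Let $w$ be a nontrivial element of $[F_r,F_r]$, let $\lambda$ be a nonempty partition, and let $s_\lambda$ be the corresponding polynomial irreducible character of $U(d)$.
If $U_1,\dots,U_r\in U(d)$ are independent and Haar-distributed, then
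\[
    \mathbb{E}\left[s_\lambda\left(w(U_1,\dots,U_r)\right)\right]=O\left((\dim s_\lambda)^{1-\pi(w)}\right)\qquad\textnormal{as }d\to\infty.
\]
\end{mcor}

\subsection*{Strategy of proof}

Marchand \cite{marchand} proved that certain inclusions of surfaces preserve $\scl$.
He puts an admissible surface in a standard form, making the cost of this negligible by passing to a cover, as in Chen's asymptotic promotion \cite{chen}.
The vanishing of a relative homology class then confines the surface to the subsurface.
One step of our proof adapts the statement of his theorem, with the subsurface replaced by a graph through which the loop $w$ factors.

Represent $w$ by an immersed loop in a graph $W$.
Among the graphs $C\to W$ in which this loop lifts to a null-homologous loop, consider those of largest Euler characteristic.
We show by induction that every admissible surface of degree $n$ satisfies $-\chi(\Sigma)/n\geq-\chi(C)$.

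If some optimal graph $C$ differs from $W$, we move the surface into $C$.
We do this gradually along a long cyclic cover, so that the only losses occur near one seam (Proposition \ref{prop:promotion}).
This auxiliary step plays the role of Marchand's isometry theorem.

If $W$ is the only optimal graph, then its Whitehead graphs have no cut vertices.
We can therefore order their vertices so as to obtain $-2\chi(W)$ ways of dividing in two the letters over an edge of $W$.
If the surface crosses each of these divisions at least $n$ times, a curvature count gives the inequality.
If it crosses one of them fewer than $n$ times, then an integral homology class is forced to vanish.
This lets us move the surface into a finer graph, at a cost of less than $n$.
By the uniqueness of $W$, the inductive bound for that graph is better by $n$, which pays for the move.

\subsection*{Outline of the paper}

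The standard form is set up in \S\ref{sec:pairings}.
In \S\ref{sec:compressed} we study compressed maps of graphs, and in \S\ref{sec:promotion} we move surfaces across them.
Theorems A and B are proved in \S\ref{sec:bound}, and Corollaries C and D in \S\ref{sec:applications}.

\section{Standard form for admissible surfaces}\label{sec:pairings}

\subsection{Graphs and multiloops}

Graphs are finite and directed, and may be disconnected.
A \emph{cell} is a vertex or an edge.
An edge $e$ has initial vertex $\iota e$ and terminal vertex $\tau e$, and is a \emph{loop} if these coincide.
Maps of graphs send vertices to vertices and edges to edges, and commute with $\iota$ and $\tau$.
A map is an \emph{immersion} if two distinct edges with the same initial vertex, or with the same terminal vertex, never have the same image.

Let $f:A\to B$ be surjective.
An \emph{intermediate graph} for $f$ is a factorisation $A\to C\to B$ into surjective maps.
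It is determined by a partition of each fibre of $f$, subject to the condition that equivalent edges have equivalent initial vertices and equivalent terminal vertices.
We regard two intermediate graphs as equal when they give the same partitions.

A \emph{multiloop} is a nonempty graph $S$ homeomorphic to a union of disjoint circles, together with an orientation of each circle.
Its edges are called \emph{letters}, and $|S|$ is their number.
A letter is \emph{positive} if its direction agrees with the orientation, and \emph{negative} otherwise.
A map $S\to W$ is \emph{balanced} if every edge of $W$ has as many positive as negative preimages.
Equivalently, it sends $[S]$ to $0\in H_1(W;\Z)$.
If $S\to W$ is balanced, then so is any composite $S\to W\to W'$.

\subsection{Pairings}

Let $S\to W$ be a balanced immersion.
An \emph{admissible surface of degree $n$} is a compact oriented surface $\Sigma$ without closed components, with a map $\Sigma\to W$ whose restriction to $\partial\Sigma$ factors through an orientation-preserving $n$-sheeted covering of $S$.
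No component of $\Sigma$ is a disc, because immersed loops are essential.
We set
\[
    \kappa(W)=\inf_\Sigma\frac{-\chi(\Sigma)}{n},
\]
leaving $S$ out of the notation.
If $W$ is connected and $S$ is one circle representing $w\in\pi_1W$, then
\begin{equation}\label{eq:scl}
    \kappa(W)=2\scl_{\pi_1W}(w)
\end{equation}
by \cite[Propositions 2.10 and 2.13]{cal-scl}.

\begin{defi}
A \emph{pairing of degree $n$} over $W$ consists of an $n$-sheeted covering $\hat S\to S$ and an involution $\sigma$ of the letters of $\hat S$.
We require that $\sigma$ exchange positive and negative letters, and that paired letters have the same image in $W$.
Gluing each letter to its partner, respecting directions, gives a graph $Y_\sigma$ with a map to $W$.
\end{defi}

Given a vertex $p$ of $\hat S$, let $l$ be the letter that follows $p$ along its circle, and let $r_\sigma(p)$ be the vertex that follows $\sigma(l)$.
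Then $r_\sigma$ is a permutation whose cycles are the vertices of $Y_\sigma$.
Writing $c(\sigma)$ for their number, we have
\[
    \chi(Y_\sigma)=c(\sigma)-\tfrac12n|S|.
\]
The next lemma is essentially due to Culler \cite{culler}.

\begin{lmm}[Standard form]\label{lmm:std}
We have $\kappa(W)=\inf_\sigma-\chi(Y_\sigma)/n$, where $\sigma$ ranges over the pairings over $W$ and $n$ is the degree of $\sigma$.
\end{lmm}
\begin{proof}
Given $\sigma$, attach one band to a collar of $\hat S$ for each pair of letters.
This gives an oriented surface $\Sigma_\sigma^\circ$ whose boundary consists of $\hat S$ and $c(\sigma)$ further circles.
Capping off the latter gives an admissible surface of Euler characteristic $\chi(Y_\sigma)$.

Conversely, make an admissible surface $\Sigma\to W$ transverse to the midpoints of the edges, relative to its boundary.
The arcs in the preimage of the midpoints define a pairing $\sigma$ on $\hat S=\partial\Sigma$.
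A regular neighbourhood of the boundary and these arcs is $\Sigma_\sigma^\circ$.
The rest of $\Sigma$ has $c(\sigma)$ boundary circles and no closed components, so its Euler characteristic is at most $c(\sigma)$.
Hence $\chi(\Sigma)\leq\chi(Y_\sigma)$.
\end{proof}

\subsection{Switches}

Let $\{l_1,l_1'\}$ and $\{l_2,l_2'\}$ be two pairs over the same edge of $W$, with $l_1$ and $l_2$ positive.
Replacing them with $\{l_1,l_2'\}$ and $\{l_2,l_1'\}$ is called a \emph{switch}.

\begin{lmm}[Cost of a switch]\label{lmm:switch}
Let $S\to W$ be a balanced immersion.
\begin{enumerate}
    \item A switch changes $\chi(Y_\sigma)$ by at most $2$.
    \item Suppose that $S\to W$ factors through a balanced map $S\to C$, and that at most $k$ letters of $S$ map to edges of $W$ with more than one preimage in $C$. Then
    \[
        \kappa(W)\leq\kappa(C)\leq\kappa(W)+k.
    \]
\end{enumerate}
\end{lmm}
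\begin{proof}
A switch composes $\sigma$, and hence $r_\sigma$, with two transpositions.
Each of them changes the number of cycles by $1$, which proves (1).

The first inequality in (2) holds because a pairing over $C$ is a pairing over $W$.
For the second, take a pairing of degree $n$ over $W$.
At most $nk/2$ of its pairs lie over edges with several preimages in $C$.
Since $S\to C$ is balanced, the letters of these pairs can be paired again so that partners have the same image in $C$.
This takes at most $nk/2$ switches, and (1) applies.
\end{proof}

\section{Compressed maps of graphs}\label{sec:compressed}

\begin{defi}
A surjective map of graphs $f:A\to B$ is \emph{compressed} if $\chi(C)\leq\chi(A)$ for every intermediate graph $C$.
\end{defi}

The name comes from the compressed subgroups of Dicks and Ventura \cite{dv}.
If $A$ is connected and $f$ is injective on rational homology, which is the type of hypothesis used in \cite{marchand}, then $f$ is compressed.

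\subsection{Subsystems and excess}

It is easier to maximise $\chi$ after linearising the set of intermediate graphs.
What we call a subsystem is a subsheaf in the sense of Friedman \cite{friedman}, and the excess is a variant of his.

Let $f:A\to B$ be surjective.
For each cell $x$ of $B$, let $K_x$ be the $\Ftwo$-vector space of subsets of $f^{-1}(x)$ of even cardinality.
The endpoint maps of $A$ induce linear maps $\iota:K_e\to K_{\iota e}$ and $\tau:K_e\to K_{\tau e}$.
A \emph{subsystem} for $f$ is a family $L$ of subspaces $L_x\subseteq K_x$ such that $\iota L_e\subseteq L_{\iota e}$ and $\tau L_e\subseteq L_{\tau e}$ for all edges $e$.
We write $L_V$ and $L_E$ for the direct sums over the vertices and over the edges, and define the \emph{excess}
\[
    \exc(L)=\dim L_E-\dim L_V.
\]
Sums and intersections of subsystems are subsystems, and
\begin{equation}\label{eq:modular}
    \exc(L+L')+\exc(L\cap L')=\exc(L)+\exc(L').
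\end{equation}
Therefore the subsystems of maximal excess are closed under sums, and there is a largest one.

An intermediate graph $C$ gives a subsystem $K^C$, consisting of the subsets that meet every fibre of $A\to C$ in an even number of cells.
It determines $C$, and
\begin{equation}\label{eq:excess}
    \exc\left(K^C\right)=\chi(C)-\chi(A).
\end{equation}
A subsystem $L$ has this form if and only if each $L_x$ is the space associated in this way to some partition of $f^{-1}(x)$.

The following lemma is a combinatorial form of an argument of Jaikin-Zapirain \cite{jaikin}, and the choice of the field $\Ftwo$ is his.

\begin{lmm}[Maximal excess]\label{lmm:partition}
The largest subsystem $L$ of maximal excess is equal to $K^C$ for some intermediate graph $C$.
\end{lmm}
\begin{proof}
We argue by induction on the difference between the numbers of cells of $A$ and $B$.
If $L=K$, take $C=B$.
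Otherwise $\exc(K)<\exc(L)$, that is, $\dim K_E/L_E<\dim K_V/L_V$.
The map $K_E/L_E\to K_V/L_V$ induced by $\iota+\tau$ is then not onto.
So there is a function $\theta$ from the vertices of $A$ to $\Ftwo$ whose linear extension vanishes on $L_V+(\iota+\tau)K_E$ but not on $K_V$.

Give each vertex $p$ of $A$ the colour $\theta(p)$, and each edge $a$ the colour $\theta(\iota a)$.
Since $\theta$ vanishes on $(\iota+\tau)K_E$, the value $\theta(\iota a)+\theta(\tau a)$ depends only on $f(a)$.
Hence splitting each fibre by colour defines an intermediate graph $B'$.
We have $B'\neq B$ because $\theta$ does not vanish on $K_V$.
Write $K^{B'}_x=K_x^0\oplus K_x^1$ according to colour.
An element of $L_x$ has even cardinality and contains an even number of cells of colour $1$, because $\theta$ vanishes on $L_V$ and $\iota L_E\subseteq L_V$.
So $L\subseteq K^{B'}$.

Let $L_x^+$ be the sum of the projections of $L_x$ to $K_x^0$ and $K_x^1$, and let $L_x^-$ be the sum of its intersections with them.
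On each edge of $B$, the maps $\iota$ and $\tau$ either preserve or exchange the two summands, so $L^+$ and $L^-$ are subsystems.
By the rank-nullity theorem, $\dim L_x^++\dim L_x^-=2\dim L_x$.
Thus $\exc(L^+)+\exc(L^-)=2\exc(L)$, and $L^+$ has maximal excess.
Since it contains $L$, it equals $L$.

This means that $L$ comes from a subsystem for $A\to B'$.
Every subsystem for $A\to B'$ gives a subsystem for $f$ with the same excess, so $L$ is also the largest one of maximal excess for $A\to B'$.
The induction hypothesis concludes the proof.
\end{proof}

\subsection{Cyclic covers}\label{subsec:covers}

Fix an edge $e_0$ of $B$.
For an edge $e$ of any graph $X$ with a map to $B$, put $\delta(e)=1$ if $e$ maps to $e_0$, and $\delta(e)=0$ otherwise.
Let $X_N$ be the $N$-sheeted cover of $X$ with cells $(x,i)$, for $i\in\Z/N$, and
\[
    \iota(e,i)=(\iota e,i),\qquad\tau(e,i)=(\tau e,i-\delta(e)).
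\]
We call $i$ the \emph{level} of the cell.
A map $f:A\to B$ lifts to $f_N:A_N\to B_N$, and the fibre of $f_N$ over $(x,i)$ is a copy of $f^{-1}(x)$.

\begin{lmm}[Passing to covers]\label{lmm:covers}
With this notation, the following hold.
\begin{enumerate}
    \item If $f$ is compressed, then every subsystem for $f_N$ has excess at most $0$.
    \item If $X$ maps to $B$ and $S\to X$ is a balanced immersion, then so is $S_N\to X_N$, and $\kappa(X_N)=N\kappa(X)$.
\end{enumerate}
\end{lmm}
\begin{proof}
By Lemma \ref{lmm:partition} and \eqref{eq:excess}, every subsystem for $f$ has excess at most $0$.
The largest subsystem of maximal excess for $f_N$ is invariant under the shift of levels.
So it consists of $N$ copies of a subsystem for $f$, and (1) follows.

The first assertion of (2) is clear.
An admissible surface of degree $n$ in $X_N$ projects to one of degree $nN$ in $X$.
An admissible surface $\Sigma$ of degree $n$ in $X$ pulls back to one of degree $n$ in $X_N$, with Euler characteristic $N\chi(\Sigma)$.
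These give the two inequalities between $\kappa(X_N)$ and $N\kappa(X)$.
\end{proof}

\section{Asymptotic promotion across a compressed map}\label{sec:promotion}

In this section we prove the following auxiliary statement.

\begin{prop}\label{prop:promotion}
Let $S\to A\xrightarrow{f}B$ be surjective maps, where $S$ is a multiloop, $S\to A$ is balanced and $S\to B$ is an immersion.
If $f$ is compressed, then $\kappa(A)=\kappa(B)$.
\end{prop}

Let $m(f)$ be the number of vertices of $A$ minus the number of vertices of $B$.
Let $s(f)$ be the number of vertices of $B$ with more than one preimage, so that $s(f)\leq m(f)$.
The proof is by induction on the pair $\left(m(f),\,m(f)-s(f)\right)$, ordered lexicographically, over all multiloops at once.
As in Howie's tower arguments \cite{howie}, the second entry will decrease when we pass to a cyclic cover.

\subsection{Reduction to immersions}

\begin{lmm}\label{lmm:reduction}
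Let $f$ be as in Proposition \ref{prop:promotion}, and assume that the proposition holds for all maps $g$ with $m(g)<m(f)$.
Then either $\kappa(A)=\kappa(B)$, or $f$ is an immersion with $\chi(A)=\chi(B)$ and $m(f)\geq1$.
\end{lmm}
\begin{proof}
A compressed map with $m=0$ is an isomorphism, since identifying edges alone increases $\chi$.
So we may ass-ume that $m(f)\geq1$.
If $f$ is a composite of two compressed maps that are not isomorphisms, then both have smaller $m$ and we are done.
Assume that there is no such factorisation.
For any intermediate graph $C$, the map $A\to C$ is compressed, and so is $C\to B$ if $\chi(C)=\chi(A)$.
Hence
\begin{equation}\label{eq:strict}
    \chi(C)\leq\chi(A)-1\quad\textnormal{for all intermediate graphs }C\neq A,B.
\end{equation}

Suppose that $\chi(B)<\chi(A)$.
Let $C$ be obtained from $A$ by identifying two vertices in the same fibre.
Then $\chi(C)=\chi(A)-1$, so $C\to B$ is compressed by \eqref{eq:strict}, and therefore $C=B$.
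Thus $f$ is bijective on edges.
The pairings over $A$ and over $B$ are then the same, and $\kappa(A)=\kappa(B)$.

Suppose finally that $\chi(A)=\chi(B)$ and that $f$ is not an immersion.
Let $C$ be obtained by folding two edges with the same image and a common initial or terminal vertex.
Their other endpoints are distinct, as otherwise $\chi(C)>\chi(A)$.
So $A\to C$ is a homotopy equivalence, and $C=B$ by \eqref{eq:strict}.
Composing admissible surfaces with a homotopy inverse shows that $\kappa(A)=\kappa(B)$.
\end{proof}

\subsection{Fronts}

We now factor most of $f_N$ into many simpler compressed maps.
The idea is to carry out the identifications behind a front that advances one level at a time, and to choose the shape of the front so as to maximise $\chi$.
A similar optimisation is used for HNN splittings in \cite{jks}.

\begin{lmm}\label{lmm:front}
Let $f:A\to B$ be a compressed immersion with $\chi(A)=\chi(B)$ and $m(f)\geq1$.
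Then there are an edge $e_0$ of $B$ and an integer $b\geq0$ such that, for every $N>b$, the map $f_N$ factors through intermediate graphs
\[
    A_N\to D_0\xrightarrow{g_0}D_1\xrightarrow{g_1}\cdots\to D_{N-b-1}\to B_N
\]
with the following properties.
\begin{enumerate}
    \item Each $g_j$ is compressed, and $m(g_j)=m(f)$.
    \item If $g_j$ is an immersion, then $s(g_j)>s(f)$.
    \item Each of the maps $A_N\to D_0$ and $D_{N-b-1}\to B_N$ is injective on the edges outside a set of at most $b+1$ levels.
\end{enumerate}
\end{lmm}
\begin{proof}
Write $m=m(f)$, and let $T$ be the set of cells $x$ of $B$ with $K_x\neq0$.
Since $f$ is an immersion, $\dim K_e\leq\dim K_v$ whenever $v$ is an endpoint of $e$.
So $T$ is a nonempty subgraph.
If $T$ were a forest, we could assign distinct endpoints to its edges, leaving some vertex unused.
This would give $\dim K_E<\dim K_V$, contrary to $\chi(A)=\chi(B)$.
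We choose $e_0$ on an embedded cycle of $T$, and form the covers of \S\ref{subsec:covers}.

A \emph{front} is a family $L$ of subspaces $L_{x,i}\subseteq K_x$, indexed by the cells $x$ of $B$ and by $i\in\Z$, such that
\[
    \iota L_{e,i}\subseteq L_{\iota e,i},\qquad\tau L_{e,i}\subseteq L_{\tau e,i-\delta(e)},
\]
and such that, for some integers $a\leq b$, we have $L_{x,i}=K_x$ when $i\leq a$ and $L_{x,i}=0$ when $i>b$.
We call $[a,b]$ a \emph{window} for $L$.
Fronts exist: take $K_x$ for $i\leq0$ and $0$ for $i>0$.
Define
\[
    \exc(L)=\sum_{i\in\Z}\left(\sum_e\dim L_{e,i}-\sum_v\dim L_{v,i}\right).
\]
This is a finite sum, because each level $i\leq a$ contributes $\chi(B)-\chi(A)=0$.
It satisfies \eqref{eq:modular}, and it is invariant under the shift $(tL)_{x,i}=L_{x,i-1}$.

A front $L$ with window $[0,N-1]$ has a \emph{truncation}, which is a subsystem for $f_N$.
It agrees with $L$ on the levels $1,\dots,N-1$, and on level $0$ it is $K_v$ on vertices and $0$ on edges.
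Its excess is $\exc(L)-m$.
Every subsystem for $f_N$ that has this form on level $0$ is a truncation.

By Lemma \ref{lmm:covers}(1) and shift-invariance, every front has excess at most $m$.
Call a front \emph{optimal} if its excess is as large as possible.
Optimal fronts are closed under shifts, and under sums by \eqref{eq:modular}.
Choose $b$ such that some optimal front has window $[0,b]$, and let $L$ be the largest optimal front with this window.

\begin{claim}
We have $L\subseteq tL$, and each $L_{x,i}$ is the space associated to a partition of $f^{-1}(x)$.
\end{claim}
\begin{proof}[Proof of the claim]
The front $L+tL$ is optimal and has window $[1,b+1]$.
The largest such front is $tL$, so $L\subseteq tL$.

For $k=0$ and $k=b$, let $E_k$ be obtained from $A_{b+1}$ by collapsing the fibres of $f_{b+1}$ over the vertices of levels $0,\dots,k$ and over the edges of levels $1,\dots,k$.
Subsystems for $E_0\to E_b$ are the same thing as fronts with window $[0,b]$, and they have the same excess.
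The second assertion now follows from Lemma \ref{lmm:partition}.
\end{proof}

For $0\leq j\leq N-b-1$, the truncation of $t^jL$ is therefore equal to $K^{D_j}$ for an intermediate graph $D_j$ of $f_N$.
The inclusions $t^jL\subseteq t^{j+1}L$ give the maps $g_j$.
Property (3) holds because $L$ vanishes above level $b$, and $t^{N-b-1}L$ is all of $K$ on the levels up to $N-b-1$.

Any intermediate graph $C$ for $g_j$ is also one for $f_N$, and $K^C$ is the truncation of a front.
As $t^jL$ is optimal, \eqref{eq:excess} gives $\chi(C)\leq\chi(D_j)$.
So $g_j$ is compressed.
For each cell $x$ of $B$, the number of cells of $D_j$ over $x$ exceeds the number of cells of $D_{j+1}$ over $x$ by the telescoping sum
\begin{equation}\label{eq:telescope}
    \sum_{i\in\Z}\left(\dim L_{x,i-j-1}-\dim L_{x,i-j}\right)=\dim K_x.
\end{equation}
Note that the nonzero terms have $1\leq i\leq N-1$.
Summing over the vertices gives $m(g_j)=m$, which proves (1).

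Call a cell of $D_{j+1}$ \emph{multiple} if it has more than one preimage under $g_j$.
By \eqref{eq:telescope}, there is a multiple cell over each cell of $T$, so $s(g_j)\geq s(f)$.
Suppose that equality holds and that $g_j$ is an immersion.
Then there is exactly one multiple vertex over each vertex $v$ of $T$; let $\ell(v)\in\{1,\dots,N-1\}$ be its level.
Each edge $e$ of $T$ has a multiple edge above it, and both endpoints of that edge are multiple because $g_j$ is an immersion.
Hence $\ell(\iota e)-\ell(\tau e)=\delta(e)$.
Adding these equations with signs around our cycle through $e_0$ gives $0=\pm1$.
This proves (2).
\end{proof}

\subsection{End of the induction}

\begin{proof}[Proof of Proposition \ref{prop:promotion}]
By Lemma \ref{lmm:reduction}, we may assume that Lemma \ref{lmm:front} applies to $f$.
Each $g_j$ satisfies the hypotheses of the proposition for the multiloop $S_N$, and $m(g_j)=m(f)$.
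If $g_j$ is not an immersion, then $\kappa(D_j)=\kappa(D_{j+1})$ by Lemma \ref{lmm:reduction}.
If it is an immersion, then $s(g_j)>s(f)$, and the same equality holds by induction.

The multiloop $S_N$ has $|S|$ letters on each level.
Lemmas \ref{lmm:covers}(2), \ref{lmm:switch}(2) and \ref{lmm:front}(3) now give
\begin{align*}
    N\kappa(A)=\kappa(A_N)&\leq\kappa(D_0)+(b+1)|S|\\
    &=\kappa(D_{N-b-1})+(b+1)|S|\\
    &\leq\kappa(B_N)+2(b+1)|S|=N\kappa(B)+2(b+1)|S|.
\end{align*}
Since $b$ does not depend on $N$, we get $\kappa(A)\leq\kappa(B)$.
The opposite inequality is part of Lemma \ref{lmm:switch}(2).
\end{proof}

\section{The lower bound}\label{sec:bound}

Throughout this section, $S$ is a multiloop and $S\to W$ is a surjective balanced immersion into a graph without loops.
An intermediate graph $C$ for this map is called \emph{balanced} if $S\to C$ is balanced.
In that case $S\to C$ satisfies the same hypotheses as $S\to W$.
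We set
\[
    \rho(W)=\min\left\{-\chi(C)\mid C\textnormal{ is a balanced intermediate graph for }S\to W\right\},
\]
and we call $C$ a \emph{minimiser} if it attains this minimum.

\subsection{Whitehead graphs}

For a vertex $v$ of $W$, the \emph{Whitehead graph} $\Wh(v)$ has one node for each edge of $W$ incident to $v$.
Each vertex of $S$ over $v$ gives an edge of $\Wh(v)$, joining the images of its two incident letters.
These images are distinct, because $S\to W$ is an immersion and $W$ has no loops.
In particular $\Wh(v)$ has at least two nodes.
The proof of the next lemma is the usual unfolding argument of Whitehead and Stallings \cite{stallings}.

\begin{lmm}[No cut vertices]\label{lmm:cut}
If $W$ is the only minimiser, then each $\Wh(v)$ is connected and remains so after deleting any one node.
\end{lmm}
\begin{proof}
If $\Wh(v)$ is disconnected, we can split $v$ into two vertices without changing the edges.
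This gives a balanced intermediate graph of larger Euler characteristic, which is impossible.

Suppose that deleting the node $e$ leaves two nonempty sets of nodes $X_1$ and $X_2$ with no edge between them.
Each vertex of $S$ over $v$ is incident to a letter over an edge in $X_1$ or in $X_2$, but not both, and we label it $1$ or $2$ accordingly.
Each letter over $e$ inherits the label of its endpoint over $v$.
Both labels occur on such letters, since $\Wh(v)$ is connected.
Splitting $v$ and $e$ according to the labels gives an intermediate graph $C\neq W$ with $\chi(C)=\chi(W)$.
The image of $[S]$ in $C$ is a $1$-cycle supported on the two copies of $e$.
These form an arc, so the cycle is zero.
Thus $C$ is a second minimiser, a contradiction.
\end{proof}

We also need the $st$-numberings of Lempel, Even and Cederbaum \cite{lec}.

\begin{lmm}\label{lmm:st}
Let $\Gamma$ be a connected graph with at least two nodes that remains connected after deleting any one node.
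Then its nodes can be totally ordered so that every node other than the first and the last has both a smaller and a larger neighbour.
\end{lmm}
\begin{proof}
Loops and multiple edges may be ignored.
By Whitney's ear decomposition, $\Gamma$ is built from a single edge by repeatedly attaching paths along two distinct endpoints.
Order the two initial nodes arbitrarily.
When a path is attached, insert its interior nodes immediately after its smaller endpoint, in the order in which they occur starting from that endpoint.
\end{proof}

\subsection{Main theorem}

\begin{thm}\label{thm:main}
Let $S\to W$ be a surjective balanced immersion of a multiloop into a graph without loops. Then
\[
    \kappa(W)\geq\rho(W).
\]
Moreover, $\kappa(C)=\kappa(W)$ for every minimiser $C$.
\end{thm}
\begin{proof}
Let $C$ be a minimiser.
Every intermediate graph for $C\to W$ is balanced, so $C\to W$ is compressed.
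Proposition \ref{prop:promotion} gives $\kappa(C)=\kappa(W)$, which is the second assertion.

We prove the first assertion for fixed $S$, by downward induction on the number of cells of $W$.
If there is a minimiser $C\neq W$, then
\[
    \kappa(W)=\kappa(C)\geq\rho(C)=\rho(W).
\]
So we assume that $W$ is the only minimiser, and in particular that $\rho(W)=-\chi(W)$.
By Lemma \ref{lmm:std}, it suffices to show that $-\chi(Y_\sigma)\geq n\rho(W)$ for each pairing $\sigma$ of degree $n$.

Using Lemmas \ref{lmm:cut} and \ref{lmm:st}, order the nodes of each $\Wh(v)$.
Let $I$ be the set of all $(v,e)$ such that $e$ is a node of $\Wh(v)$ other than the first and the last.
Then
\[
    |I|=\sum_v(\deg v-2)=-2\chi(W).
\]
Let $l$ be a letter of $S$ or $\hat S$ over an edge $e$ incident to $v$.
We say that $l$ \emph{rises at $v$} if the other letter at its endpoint over $v$ maps to a node of $\Wh(v)$ larger than $e$.
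For $(v,e)\in I$, some letters over $e$ rise at $v$ and some do not.
A pair of $\sigma$ over $e$ is \emph{mixed at $v$} if exactly one of its two letters rises at $v$.
Let $x(v,e)$ be the number of such pairs.

\begin{claim}\label{claim:curvature}
We have $-2\chi(Y_\sigma)\geq\sum_{(v,e)\in I}x(v,e)$.
\end{claim}
\begin{proof}[Proof of the claim]
Let $y$ be a vertex of $Y_\sigma$ over $v$.
The edges of $Y_\sigma$ at $y$ are cyclically ordered, with consecutive edges meeting at a vertex of $\hat S$.
Their images form a closed walk of length $\deg y$ in $\Wh(v)$, in which consecutive nodes are distinct.
An edge at $y$ is mixed at $v$ exactly when its node lies strictly between the previous and the next node of the walk.
This fails at a maximum and at a minimum of the walk.
So at most $\deg y-2$ of the edges at $y$ are mixed at $v$.
Summing over $y$ proves the claim.
\end{proof}

If $x(v,e)\geq n$ for all $(v,e)\in I$, then Claim \ref{claim:curvature} gives $-\chi(Y_\sigma)\geq-n\chi(W)$, as required.
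Otherwise, fix $(v,e)\in I$ with $x=x(v,e)<n$.
Let $U$ be the set of letters of $S$ over $e$ that rise at $v$, and let $u_+$ and $u_-$ be the numbers of positive and negative letters in $U$.
Write $x=x_++x_-$, sorting the mixed pairs by the sign of their rising letter.

\begin{claim}\label{claim:vanishing}
We have $u_+=u_-$ and $x_+=x_-$.
\end{claim}
\begin{proof}[Proof of the claim]
Count the lifts of $U$ to $\hat S$ with signs.
A pair that is not mixed contributes $0$, so
\[
    n(u_+-u_-)=x_+-x_-.
\]
The right-hand side has absolute value less than $n$, so both sides vanish.
\end{proof}

Let $W'$ be obtained from $W$ by replacing $e$ with two parallel edges.
Lift $S$ to $W'$ by sending $U$ to one of them and the remaining letters over $e$ to the other.
This lift is surjective because $(v,e)\in I$, and it is balanced by Claim \ref{claim:vanishing}.
Every balanced intermediate graph for $S\to W'$ is also one for $S\to W$, and is different from $W$.
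Since $W$ is the only minimiser, the induction hypothesis gives
\[
    \kappa(W')\geq\rho(W')\geq\rho(W)+1.
\]

Switching a pair counted by $x_+$ with a pair counted by $x_-$ produces two pairs that are not mixed.
By Claim \ref{claim:vanishing}, we can remove all the mixed pairs over $e$ with $x/2$ such switches.
The result is a pairing $\sigma'$ of degree $n$ over $W'$, and Lemma \ref{lmm:switch}(1) gives
\[
    -\chi(Y_\sigma)\geq-\chi(Y_{\sigma'})-x\geq n\left(\rho(W)+1\right)-x>n\rho(W).\qedhere
\]
\end{proof}

\subsection{Primitivity rank}

We now translate Theorem \ref{thm:main} into the language of groups.

\begin{mthm}{B}[Subgroups of small rank]
Let $F$ be a free group and let $w\in[F,F]$ be nontrivial.
Then there is a subgroup $H\leq F$ such that
\[
    w\in[H,H],\qquad\rk H\leq2\scl_F(w)+1,\qquad\scl_H(w)=\scl_F(w).
\]
\end{mthm}
\begin{proof}
Conjugating $w$, or passing to a free factor that contains it, does not change $\scl$.
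So we may assume that $w$ is cyclically reduced and involves every element of a finite basis of $F$.
Let $W$ be the corresponding rose, with each petal subdivided into two edges.
Then $w$ is represented by a surjective balanced immersion $S\to W$ of a single circle.

Let $C$ be a minimiser.
It is connected, being a quotient of $S$.
Base it at the image of the starting point of $w$, and let $H$ be the image of $\pi_1C$ in $F$.
The loop $S$ is null-homologous in $C$, so $w\in[H,H]$.
By Theorem \ref{thm:main} and \eqref{eq:scl},
\[
    \rk H\leq1-\chi(C)=1+\rho(W)\leq1+\kappa(W)=1+2\scl_F(w).
\]
Finally, homomorphisms do not increase $\scl$, so
\[
    2\scl_F(w)\leq2\scl_H(w)\leq\kappa(C)=\kappa(W)=2\scl_F(w).\qedhere
\]
\end{proof}

\begin{mthm}{A}[Heuer's conjecture]
Let $F$ be a free group and let $w\in[F,F]$ be nontrivial. Then $\scl_F(w)\geq(\pi(w)-1)/2$.
\end{mthm}
\begin{proof}
Let $H$ be given by Theorem B.
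An element of a free basis of $H$ is nonzero in the abelianisation of $H$, whereas $w\in[H,H]$.
Hence $\pi(w)\leq\rk H\leq2\scl_F(w)+1$.
\end{proof}

\section{One-relator groups and word measures}\label{sec:applications}

\subsection{One-relator groups}

Louder and Wilton \cite{lw} proved that, for $w$ nontrivial and not primitive, $\pi(w)$ is the least number of generators of a non-free subgroup of $F/\langle\!\langle w\rangle\!\rangle$.

\begin{proof}[Proof of Corollary C]
By Theorem A, this number is at most $2\scl_F(w)+1$.
If all two-generator subgroups are free, then it is at least $3$, and so $\scl_F(w)\geq1$.
\end{proof}

\subsection{Word measures on unitary groups}

We use the following theorem of Magee and Puder \cite{mp}.
Let $w_1,\dots,w_k\in F_r$ be nontrivial.
Consider the compact oriented surfaces without closed components that map to a $K(F_r,1)$ and have $k$ boundary circles, representing $w_1,\dots,w_k$.
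Assume that there is such a surface, and let $\chi_{\max}$ be the largest Euler characteristic of one.
Then, for independent Haar-distributed $U_1,\dots,U_r\in U(d)$,
\[
    \mathbb{E}\left[\prod_{i=1}^k\tr w_i(U_1,\dots,U_r)\right]=O\left(d^{\chi_{\max}}\right)\qquad\textnormal{as }d\to\infty.
\]

\begin{proof}[Proof of Corollary D]
Let $n$ be the size of the partition $\lambda$.
The character $s_\lambda(U)$ is a linear combination, with coefficients independent of $d$, of products $\tr(U^{j_1})\cdots\tr(U^{j_k})$ with $j_i\geq1$ and $j_1+\cdots+j_k=n$.
A surface bounding $w^{j_1},\dots,w^{j_k}$ is admissible of degree $n$ for $w$.
By Theorem A, its Euler characteristic is at most
\[
    -2n\scl_{F_r}(w)\leq n\left(1-\pi(w)\right).
\]
So the expectation is $O\left(d^{\,n(1-\pi(w))}\right)$.
This is the stated bound, because $\dim s_\lambda$ is a polynomial of degree $n$ in $d$.
\end{proof}

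\end{document}
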